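# Deterministic Slepian–Wolf coding of individual sequences: $k$ edits cost $O(k\log n)$ bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alice holds an arbitrary string $x$ of length $n$. Bob holds a string $y$, unknown to Alice, within edit distance $k$ of $x$. We give a deterministic polynomial-time scheme in which Alice sends one message of $O(k\log n)$ bits and Bob always recovers $x$. For binary strings this is optimal up to a constant factor whenever $k\le n^{1-\varepsilon}$. The best previous deterministic polynomial-time bound was $O(k\log^2(n/k))$. When block moves are also allowed, we obtain $O(k\log n\,(\log\log n)^2)$ bits, which in the same range improves even on the known randomized schemes.

## 1. Introduction

Merhav [1] proves a Slepian–Wolf theorem for individual sequences: $x$ can be sent at its conditional Lempel–Ziv complexity $\rho_{\rm LZ}(x|y)$, although only the decoder has $y$. His code is drawn at random, can err, and is decoded by exhaustive search. The Lempel–Ziv algorithm [2] for a single sequence is deterministic, efficient, and correct on every input. One would like a Slepian–Wolf code with the same three properties.

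For conditional Lempel–Ziv complexity, no such code exists. Given any $x$ and $x'$, put $y_i=(x_i,x_i')$. Then $\rho_{\rm LZ}(x|y)=\rho_{\rm LZ}(x'|y)=0$, so a deterministic encoder that works for all pairs of complexity zero must be injective.

This obstruction disappears when closeness is measured by a metric [3, 4]. For Hamming distance $k$, a Reed–Solomon syndrome of $O(k\log n)$ bits solves the problem. For edit distance (insertions, deletions and substitutions), the problem is called *document exchange*. Orlitsky [3] showed in 1991 that $O(k\log n)$ bits suffice, using time exponential in $k$. He left open whether this can be done efficiently.

### Previous and new bounds

The earlier bounds below are for binary strings. A *block move* removes a substring of any length and reinserts it elsewhere.

| Operations | Source | Bits | Type |
|---|---|---|---|
| edits | Orlitsky [3] | $O(k\log n)$ | deterministic, time exponential in $k$ |
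| edits | Belazzougui [5] | $O(k^2+k\log^2 n)$ | deterministic |
| edits | Cheng–Jin–Li–Wu [6], Haeupler [7] | $O(k\log^2\frac nk)$ | deterministic |
| edits | Haeupler [7] | $O(k\log\frac nk)$ | randomized |
| edits | **Theorem 1** | $O(k\log n)$ | deterministic |
| edits, moves | Irmak–Mihaylov–Suel [8] | $O(k\log n\log\frac nk)$ | randomized |
| edits, moves | Cheng–Jin–Li–Wu [9] | $O(k\log n\log^2\frac n{k\log n})$ | deterministic |
| edits, moves | **Theorem 2** | $O(k\log n(\log\log n)^2)$ | deterministic |

The bound $O(k\log n)$ was also known in three weaker settings:

- with time $n^{O(k)}$ [10, 11];
- for uniformly random $x$ [6];
- for error-correcting codes, where the encoder may restrict the set of strings [6]. See [12, 13] for recent improvements of the constant when $k$ is fixed.

Throughout, the alphabet is $\Sigma=\{0,\dots,\sigma-1\}$ with $2\le\sigma\le n$, and $1\le k\le n$. Both parties know $n$, $k$ and $\sigma$.

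**Theorem 1.** There are deterministic algorithms $\mathrm{Enc}$ and $\mathrm{Dec}$, running in time $n^{O(1)}$ with an exponent independent of $k$, such that the following holds. For every $x\in\Sigma^n$, the message $\mathrm{Enc}(x)$ has $O(k\log n)$ bits, and $\mathrm{Dec}(\mathrm{Enc}(x),y)=x$ for every $y$ within edit distance $k$ of $x$.

**Theorem 2.** The same holds for all $y$ obtained from $x$ by at most $k$ edits and block moves, with $O(k\log n\,(\log\log n)^2)$ bits.

Any scheme must distinguish the $\binom nk(\sigma-1)^k$ strings at Hamming distance $k$ from a fixed $y$. It therefore needs at least $k\log_2((\sigma-1)n/k)$ bits. So for each fixed $\varepsilon>0$, Theorem 1 is optimal up to a constant factor if $k\le n^{1-\varepsilon}$, and it is optimal for all $k$ if $\sigma\ge n^\varepsilon$.

We do not reach $O(k\log(n/k))$ for binary strings when $k=n^{1-o(1)}$. The constants and the exponent of the running time are large.

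### Method

The schemes of [6, 7, 8] correct $O(k)$ hash values at each of about $\log(n/k)$ length scales. For a random string, $O(1)$ rounds suffice, because short substrings are unique. The difficulty is that an arbitrary string may repeat itself at every scale.

We remove the repetitions by giving Bob a dictionary of frequent substrings of $x$. With a fixed frequency threshold, one edit could change this dictionary at every scale. Our main idea is to use **a threshold that increases with the scale**. Along a chain of nested substrings, frequencies decrease while thresholds increase, so at most one member of the chain is near its threshold. Sections 3 and 4 use this to transmit the whole dictionary with $O(k\log n)$ bits.

Relative to this dictionary, $x$ splits into segments. Each occurs only $O(\log^2 n)$ times and consists of only $O(\log^2n)$ dictionary fragments (Section 5). Bob then learns the sequence of segment names (Section 6) and finally their contents (Section 7).

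The hierarchy in Section 3 is a variant of locally consistent parsing [14, 15, 16]. Section 7 uses the layered hashing of [8], and the short hashes and small-bias derandomization of [6].

## 2. Conventions and tools

Put $L=\lceil\log_2n\rceil+1$, so that $|y|\le 2n\le 2^L$. We assume that $n$ exceeds an absolute constant, since otherwise Alice can send $x$. All implied constants are absolute. In particular, each bound $O(k)$ is a fixed multiple of $k$ known to both parties.

The message consists of several parts, each padded to a fixed length. Alice computes all of them from $x$, and Bob reads them in order.

The *word* of an interval of positions is the substring occupying it. Two strings are *$(P,E)$-close* if each can be cut into the same at most $P$ *common pieces* and at most $E$ extra letters.

In both theorems, $x$ and $y$ are $(3k+1,k)$-close. In Theorem 1 the pieces occur in the same order. We fix such a decomposition for the analysis.

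An interval is *intact* if it lies inside a common piece. It then has a *twin*, the corresponding interval of the other string. A position is *exposed* if it is an extra letter or the first or last position of a piece. There are $O(k)$ exposed positions, and every interval that is not intact contains one.

We use four known tools.

**(T1) Syndromes.** Let $v$ be a vector with $n^{O(1)}$ entries of $b$ bits each. There is a message of $O(t(b+L))$ bits from which anyone holding a vector that differs from $v$ in at most $t$ entries can recover $v$. Both algorithms take polynomial time. This follows from interleaved Reed–Solomon syndromes.

We say that Alice *syncs* $v$. To sync a subset of a universe of size $n^{O(1)}$, she syncs its indicator vector. Whenever Bob's prediction of an entry is undefined or out of range, he uses a default value.

**(T2) Document exchange [6, 7].** Binary strings of length $m$ have deterministic polynomial-time document exchange for $t$ edits with $O(t\log^2m)$ bits. By writing letters in binary, we get sketches of $O(t\log^3c)$ bits for strings of length at most $c$ over $\{0,\dots,c\}$.

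**(T3) Small-bias spaces [17].** In time $(M/\eta)^{O(1)}$ one can list a multiset in $\mathbb F_2^M$ on which every nonzero linear form has bias at most $\eta$. On a random member, any $r$ independent linear forms all vanish with probability at most $2^{-r}+\eta$.

**(T4) Fingerprints [18].** Any $m$ distinct $\ell$-bit integers remain distinct modulo some prime of size $(m\ell)^{O(1)}$. Indeed, the product of their differences has at most $m^2\ell$ prime factors.

Encode words injectively as integers. Alice first sends a prime of $O(L)$ bits that separates all substrings of $x$ and all single letters. The *name* of a word is its residue modulo this prime. Other words, including substrings of $y$, may have colliding names.

## 3. A hierarchy of overlapping substrings

For every string $s$ of length at most $2n$, we define intervals called *nodes*, arranged in levels.

We first recall deterministic coin tossing [14]. For distinct bit strings $a,b$ of equal length, put $\kappa(a,b)=2p+a_p$, where $p$ is the first index at which they differ. If $a\ne b$ and $b\ne c$, then $\kappa(a,b)\ne\kappa(b,c)$.

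Encode all words of length at most $2n$ as bit strings of one length $n^{O(1)}$, and put
$$\chi(a,b,c)=\kappa(\kappa(a,b),\kappa(b,c)),$$
writing the inner values with a fixed number $O(L)$ of bits. Then $\chi$ takes $O(L)$ values. In a list of words whose adjacent members differ, adjacent triples get different values.

The nodes of level $0$ are the single positions. Suppose the nodes of level $j$ are $v_1,\dots,v_m$, from left to right, with words $w_1,\dots,w_m$.

- If $j$ is even, a *separator* is a pair $(v_i,v_{i+1})$ with $w_i\ne w_{i+1}$.
- If $j$ is odd, adjacent words differ, as we check below. Put $\chi_i=\chi(w_i,w_{i+1},w_{i+2})$. A *separator* is a tuple $(v_i,\dots,v_{i+4})$ with $\chi_i<\chi_{i+1}>\chi_{i+2}$.

Each two consecutive separators define a node of level $j+1$. Its *children* are the level-$j$ nodes from the beginning of the first separator to the end of the second. The node is the union of its children.

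A *run* of level $j$ is the union of one or more consecutive level-$j$ nodes having the same word.

**Lemma 1.**

(a) Within a level, left ends and right ends are strictly increasing, and consecutive nodes overlap or abut. Every left (right) end at level $j+1$ is a left (right) end at level $j$.

(b) The level-$j$ nodes of $s$ inside an interval $I$ are exactly the level-$j$ nodes of the word of $I$, viewed as a string by itself. At odd levels, adjacent nodes have different words.

(c) No node has level above $2L$. Each position lies in at most $10$ nodes of each level.

(d) The children of a node form $O(L)$ runs. All but $O(L)$ of the maximal level-$j$ runs lie inside a node of level $j+1$.

(e) A node inside a level-$j$ run has level at most $j$ and lies inside one of the nodes forming the run.

(f) The word of a node determines its level, its children, and the offset at which the next node of that level starts, if there is one.

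*Proof.* We prove (a) and (b) by induction on the level. Part (a) is immediate, because consecutive nodes of positive level share a separator.

By (a), the level-$j$ nodes inside $I$ form a contiguous sublist. Whether a tuple is a separator depends only on its words. A node of level $j+1$ lies inside $I$ exactly when all its children do. This gives the first claim of (b), and shows that the word of a level-$(j+1)$ node determines its children.

For even $j$, the children of two consecutive level-$(j+1)$ nodes read $ab^tc$ and $bc^{t'}d$, with $a\ne b$. Their first children differ, so their words differ.

For odd $j$, a sequence of $\chi$-values without an interior local maximum decreases and then increases, so it has length $O(L)$. Hence a list of consecutive nodes containing no separator has length $O(L)$. This proves (d) for odd $j$, where runs are single nodes. For even $j$, the children form three runs, and every maximal run except the first and last is the middle run of some node.

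For (c), note that at odd levels two separators cannot start at adjacent nodes. The number of nodes never increases and is at least halved every two levels, which bounds the height.

Now let a position lie in $\omega$ nodes of level $j$. These are consecutive. Let separators at this level have $r$ nodes, where $r=2$ or $5$. Among the level-$(j+1)$ nodes containing the position, all but the first begin with a separator whose starting index lies in a fixed range of $\omega+r-1$ indices. Their number is therefore at most $\omega+2$ for even $j$, and at most $1+\lceil(\omega+4)/2\rceil$ for odd $j$. By induction, $\omega\le8$ at even levels and $\omega\le10$ at odd levels.

For (e), a run contains no separator of its level, and hence no node of higher level. The level-$(j-1)$ nodes inside a union of consecutive level-$j$ nodes are exactly their children. These children are consecutive and have the same union. Descend by induction.

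For (f), parts (b) and (e) show that a word has at most one level. The next node starts at offset $1$ at level $0$, and otherwise at the start of the second separator. ∎

By (b), every occurrence of a node's word, in any string, is a node of the same level. We call such words *node words*.

**Lemma 2.** The nodes containing a given position $p$, taken over all levels, can be partitioned into at most $100$ chains under inclusion.

*Proof.* For a level-$j$ node $v\ni p$, let $\alpha(v)$ be the number of level-$j$ left ends in $[\min v,p]$. Let $\alpha'(v)$ be the number of level-$j$ right ends in $[p,\max v]$. By Lemma 1(a), every counted end belongs to a node containing $p$. So both numbers lie in $\{1,\dots,10\}$.

Suppose $u$ and $v$ have the same pair $(\alpha,\alpha')$, and levels $i\le j$. Moving left from $p$, the $\alpha$-th level-$i$ left end is $\min u$, and the $\alpha$-th level-$j$ left end is $\min v$. Level-$j$ left ends are also level-$i$ left ends, so $\min v\le\min u$. Likewise $\max v\ge\max u$. Thus $u\subseteq v$. ∎

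## 4. Sending a dictionary

The *recipe* of a node word of positive level lists its runs of children. Each run is given by the name of the child word and the number of copies. By Lemma 1(d), we can pad all recipes to exactly $g=O(L)$ entries of $O(L)$ bits. By Lemma 1(f), the word can be rebuilt from its recipe and the words of its children.

Let $N_s(w)$ be the number of occurrences of $w$ in $s$. Put $T=g+10$, and define
$$\Phi(s)=\{(w,t):\ w\text{ is a node word of level }j\ge1,\quad 1\le t\le g,\quad N_s(w)\ge jT+t\}.$$
Alice will reveal the $t$-th entry of the recipe of $w$ exactly when $(w,t)\in\Phi(x)$. So a recipe is revealed one entry at a time as the frequency of its word grows.

**Lemma 3.** $|\Phi(x)\,\triangle\,\Phi(y)|=O(k)$.

*Proof.* Extend $N$ and $\Phi$ to collections of strings by adding occurrence counts. We show that cutting one string in two removes at most $1000$ elements from $\Phi$. A cut adds no elements.

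Cut after position $p$. Every destroyed occurrence of a node word is a node containing $p$. By Lemma 1(c), each count drops by at most $10$.

Call a word *affected* if it loses some pair $(w,t)$. If an affected word has level $j$, its count $N(w)$ before the cut satisfies
$$jT<N(w)<(j+1)T.$$

Let $u\subsetneq v$ be nodes with words $w_u,w_v$. Their levels satisfy $i<j$. Each occurrence of $w_v$ contains an occurrence of $w_u$ at a fixed offset, so $N(w_u)\ge N(w_v)$. If both words were affected, we would have
$$(i+1)T>N(w_u)\ge N(w_v)>jT\ge(i+1)T,$$
which is impossible.

Thus each chain in Lemma 2 accounts for at most one affected word. At most $100$ words are affected, and each loses at most $10$ pairs.

With $O(k)$ cuts, both $x$ and $y$ become the collection of common pieces together with some single letters. Single letters contribute nothing to $\Phi$. ∎

Alice syncs the set
$$\{(\mathrm{name}(w),\ t,\ \text{the }t\text{-th entry of the recipe of }w):(w,t)\in\Phi(x)\}.$$
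Its universe has size $n^{O(1)}$. Bob predicts it by applying the same map to $\Phi(y)$. Applying a map cannot enlarge a symmetric difference, so this costs $O(kL)$ bits, even if names collide in $y$.

Define the *dictionary*
$$D=\Sigma\cup\{w:(w,g)\in\Phi(x)\}.$$
It has two properties.

**(D1)** Every node inside an occurrence of a word of $D$ has its word in $D$. Indeed, its count is no smaller and its level is no larger.

**(D2)** A node word outside $D$ occurs fewer than $c:=(2L+1)T=O(L^2)$ times in $x$.

Names separate the substrings of $x$, so Bob has the complete recipe of every word in $D\setminus\Sigma$. By (D1), he can rebuild these words recursively. **From now on, both parties know $D$.**

## 5. Segments

The following definitions use the fixed dictionary $D$ and apply to both $x$ and $y$.

A *known run* is a run whose nodes have their word in $D$. A word is *light* if it is a substring of the word of a known run in some string of length at most $2n$. Otherwise it is *heavy*. An interval is light or heavy according to its word.

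By Lemma 1(f), the word of a run is determined by its node word and the number of copies. So there are $n^{O(1)}$ light words, and both parties can list them. Each has an index of $O(L)$ bits.

An *anchor* is a node that is minimal, under inclusion, among the nodes whose words are outside $D$. We need three facts.

- Whether an interval is an anchor, or a known run, depends only on its word. This follows from Lemma 1(b).
- Anchors are heavy. This follows from Lemma 1(e) and (D1).
- No anchor contains another. Hence their left and right ends increase together, and by Lemma 2 each position lies in at most $100$ anchors.

A *run mark* is the left end of a known run that is maximal, under inclusion, among the known runs of all levels. A *mark* is a run mark or the left end of an anchor. Every letter is a known run, so the first position is a mark.

An interval is *framed* if it starts at a mark and is followed by a mark or by the end of the string. Its *marked word* is its word together with the locations of its marks.

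The minimal framed intervals are called *tokens*. **Every token is light.** Indeed, a maximal known run containing the token's last position starts at a mark, so it contains the whole token.

Cut the string just before the left end of each anchor. The resulting nonempty intervals are the *segments*. They are framed. Every segment, except possibly the first, starts at the left end of an anchor, which we call its anchor.

**Lemma 4.** Every segment contains $O(L^2)$ tokens.

*Proof.* Let the segment be $[p,p'-1]$. We count the inclusion-maximal known runs of level $j$ that start in it.

Each is a maximal level-$j$ run. By Lemma 1(d,e), all but $O(L)$ of them lie strictly inside a node $v$ of level $j+1$. By maximality, the word of $v$ is outside $D$, so $v$ contains an anchor.

No anchor starts strictly between $p$ and $p'$. Since $v$ meets the segment, it must contain $p$ or $p'$. There are at most $20$ such nodes $v$, and each contains $O(L)$ maximal level-$j$ runs. Sum over the levels. ∎

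Call a framed interval *faithful* if it is intact and its twin is framed and has the same marked word. A *true pair* is a pair of twin segments with the same marked word and the same anchor word. A segment belonging to a true pair is called *true*.

**Lemma 5.** In either string:

(a) In any family of pairwise disjoint heavy framed intervals, all but $O(k)$ are faithful.

(b) All but $O(k)$ segments are true.

*Proof.* We first show the following.

> $(*)$ Let $I,I'$ be heavy intervals with $\max I<p\le\min I'$, and suppose $[\min I,\max I']$ is intact. Then $p$ is a run mark if and only if its twin is.

A known run containing $p$ cannot contain $I$ or $I'$, so it lies inside $[\min I,\max I']$. The same holds in the other string. Thus the known runs containing $p$ correspond exactly to those containing its twin. These runs determine whether the position is a run mark, which proves $(*)$.

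(a) Order the intervals as $I_1,I_2,\dots$. Discard the first, the last, and every $I_i$ for which $[\min I_{i-1},\max I_{i+1}]$ is not intact. An exposed position lies in at most three of these ranges, so we discard $O(k)$ intervals.

For each remaining interval, $(*)$ shows that run marks agree with those of the twin, both inside the interval and at the next position.

The twin of an intact anchor is an anchor, and only $O(k)$ anchors in either string are not intact. So the left ends of anchors disagree at only $O(k)$ pairs of twin positions. Each such pair spoils at most two more intervals.

(b) Let the anchors be $A_1,\dots,A_m$, in order. For $100<i<m$, put $H_i=[\min A_{i-100},\max A_{i+1}]$. Since a position lies in at most $100$ anchors, $A_{i-100}$ ends before $A_i$ begins. For the same reason, a position lies in at most $201$ of the $H_i$. Hence all but $O(k)$ of the $H_i$ are intact.

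Suppose $H_i$ is intact. The twins of $A_i$ and $A_{i+1}$ are anchors. They are consecutive, because an anchor between them would lie inside the twin of $H_i$ and would give an anchor between $A_i$ and $A_{i+1}$. So the segment starting at $A_i$ has a twin segment with the same anchor word. Their marks agree by $(*)$, applied to $A_{i-100}$ and $A_{i+1}$. ∎

Fix $K=O(k)$ bounding the number of segments in either string that are not true.

Alice sends a second prime of $O(L)$ bits, separating all marked words of intervals of $x$. It defines the names of marked words. The *label* of a segment consists of the name of its anchor word (or a blank) and the name of its marked word.

Let $X$ and $Y$ be the label sequences of $x$ and $y$. By (D2), no label occurs more than $c$ times in $X$.

Two adjacent true segments inside one common piece have adjacent twins. Hence $X$ and $Y$ are $(O(k),O(k))$-close. In the setting of Theorem 1, their pieces occur in the same order.

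## 6. Sending the labels

**Lemma 6.** In the setting of Theorem 1, Bob can learn $X$ from $O(kL)$ bits.

*Proof.* Add a start symbol and an end symbol to $X$ and $Y$. For a symbol $a$, let $\lambda_a(X)$ list the successors of the occurrences of $a$, in order. As in the classical encoding of Euler tours, these lists determine $X$: begin at the start symbol, and repeatedly take the first unused entry of the current symbol's list.

Let $e_a$ be the edit distance between $\lambda_a(X)$ and $\lambda_a(Y)$. Adjacent pairs inside common pieces contribute the same entries to both lists, in the same order. There are $O(k)$ other adjacent pairs. Therefore
$$\sum_a e_a\le e\qquad\text{for some known }e=O(k).$$

Alice syncs the set of adjacent pairs occurring in $X$, using $O(kL)$ bits. Both parties replace each entry of the list for $a$ by its rank among the distinct successors of $a$ in $X$. Bob writes $0$ for an entry that is not among them. This does not increase $e_a$. Alice's lists now have length at most $c$ and entries in $\{1,\dots,c\}$.

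There is one round for each $t=1,2,4,\dots$, ending with the first $t\ge c$. Let $\mathrm{sk}_t$ be the sketch from (T2) for $t$ edits. In the last round, let it be the list itself. In all cases it has $O(t\log^3c)$ bits.

Bob keeps a guess for each of Alice's lists, initially his own list. Before round $t$, his guess is correct whenever $e_a\le t/2$. Thus at most $\lfloor2e/t\rfloor$ guesses are wrong.

Alice syncs the vector $(\mathrm{sk}_t(\lambda_a(X)))_a$ for that many differences, and Bob predicts it from his guesses. He then decodes each sketch against his original list, with a polynomial time limit. His new guess is correct whenever $e_a\le t$. After the last round all guesses are correct.

The rounds cost
$$\sum_t O\!\left(\frac et\,(L+t\log^3c)\right)=O(kL+k\log^4c)=O(kL)$$
bits, because $c=O(L^2)$. ∎

## 7. Recovering the segments

### 7.1 Blocks

Parse each segment greedily from the left into *phrases*. The next phrase is the shortest heavy union of consecutive tokens. If the whole remainder is light, it forms the last phrase.

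A phrase is its last token preceded by a light, possibly empty, word. So it is described by two indices of light words, which take $O(L)$ bits.

Let $F=\lceil\sqrt L\rceil$. By Lemma 4, there is a constant $h$ such that every segment has at most $F^h$ phrases. For $0\le d\le h$, group the phrases of each segment, from the left, into *blocks of depth $d$*. Each has $F^{h-d}$ phrases, except that the last may have fewer. Then:

- Blocks of depth $0$ are segments, and blocks of depth $h$ are phrases.
- A block splits into at most $F$ blocks of the next depth, and its marked word determines theirs.
- At each depth, all blocks of a segment except possibly the last are heavy.

The *address* of a block of $x$ consists of the index of its segment and its index within that segment. The *table* of depth $d$ assigns to each address the marked word of that block, or a blank if there is no such block. Bob has a *good table* if his version is wrong at only $O(k)$ addresses.

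At depth $0$, Bob finds an order-preserving matching of equal labels between $X$ and $Y$ that leaves at most $K$ segments of $x$ unmatched. The true pairs show that one exists. He copies the marked words of the matched segments of $y$.

A true segment of $y$ has a marked word that occurs in $x$, and names separate such words. So every copy from a true segment is correct. Bob makes at most $2K$ errors and has a good table of depth $0$.

We now pass from depth $d-1$ to depth $d$ using $O(kL)$ bits.

### 7.2 Short tags

Group the segments of $x$ into *windows* of $\Delta=cL$ consecutive segments. The last window may be shorter. A window contains $L^{O(1)}$ framed intervals. Below, the name of a framed interval means the name of its marked word.

**A local hash.** For a window $G$, consider the framed intervals inside the union of $G$ and its neighbouring windows. Let $q_G$ be the least prime separating their distinct names. By (T4), $q_G=L^{O(1)}$.

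This prime depends only on the marked words of the segments in those windows. So Bob's depth-$0$ table predicts all but $O(k)$ of the primes, and Alice syncs them with $O(kL)$ bits.

**A global hash.** Let $Q=L^{O(1)}$, with $Q\ge8$, bound the square of the number of framed intervals in a window. Put $b=2\lceil\log_2Q\rceil$. View names as vectors over $\mathbb F_2$. Alice chooses a matrix $M_\beta$ with $b$ rows for each address $\beta$.

The *tag* of a marked word $u$ at an address $\beta$ in window $G$ is
$$\mathrm{tag}_\beta(u)=\bigl(\mathrm{name}(u)\bmod q_G,\ \ M_\beta\,\mathrm{name}(u)\bigr).$$
It has $O(\log L)$ bits.

A *collision* is a pair $(B,J)$, where $B$ is a depth-$d$ block of $x$ and $J$ is a framed interval of $x$, whose marked words differ but have the same tag at the address of $B$. By the choice of $q_G$:

**(H1)** There is no collision $(B,J)$ with $J$ inside the union of the window of $B$ and its neighbours.

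**Lemma 7.** In polynomial time, Alice can choose the matrices, with a total description of $O(L)$ bits, so that:

**(H2)** For any windows $G,G'$, at most $L$ blocks of $G$ collide with an interval inside $G'$.

*Proof.* Put $r=\lceil6L/b\rceil\le L$. Draw all matrix entries from the space in (T3), with $\eta=2^{-br}$. Since $br=O(L)$, this space has size $n^{O(1)}$.

Fix $r$ distinct blocks and, for each, a framed interval with a different marked word. For all $r$ pairs to be collisions, $br$ nonzero linear forms in disjoint sets of matrix entries must vanish. This has probability at most $2^{1-br}$.

There are at most $2^{2L}$ pairs of windows, and at most $Q^r\le2^{br/2}$ choices within each pair. So (H2) fails with probability at most
$$2^{2L+1-br/2}\le2^{1-L}<1.$$
Alice tests every point of the space and sends the index of a good one. ∎

Now Alice syncs the vector that lists, for each block of depth $d-1$, the tags of its sub-blocks. An entry has $O(F\log L)=O(L)$ bits. Bob's good table predicts all but $O(k)$ entries, so the cost is $O(kL)$. Bob now knows the address and tag of every block of depth $d$.

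### 7.3 Alignment

Bob considers two kinds of matches.

- A *block match* pairs a depth-$d$ block $B$ of $x$ with a heavy framed interval of $y$ that has the same tag at the address of $B$.
- A *segment match* pairs a segment $S$ of $x$ with a segment $S'$ of $y$ having the same label. We require that they have equally many depth-$d$ blocks, and that corresponding blocks have equal tags at the addresses in $S$. The match pairs off these blocks.

An *alignment* is a family of matches that are disjoint and in the same order in both strings. It is *admissible* if at most $K$ segments of $x$ have no segment match, and at most $K'$ depth-$d$ blocks of $x$ have no partner.

For a suitable $K'=O(k)$, an admissible alignment exists. Match all true pairs, and in the remaining segments match each faithful heavy block with its twin. This leaves at most $K$ light blocks and, by Lemma 5(a), $O(k)$ heavy blocks.

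Bob can test each possible match from the labels and tags. So he can find an admissible alignment by dynamic programming over the number of blocks processed, the position in $y$, and the two counters. He fills his table by copying the marked word of each block's partner.

**Lemma 8.** Every admissible alignment gives a good table.

*Proof.* At most $K'$ blocks have no partner. It remains to count the *wrong pairs* $(B,J)$, in which the partner $J$ has a different marked word from $B$.

*Step 1: reduction to collisions.* A segment match with a true segment of $y$ contains no wrong pair, since equal labels then imply equal marked words. So a wrong pair with light $J$ uses the last block of a segment of $y$ that is not true. There are at most $K$ such pairs.

The heavy partners are disjoint, so all but $O(k)$ are faithful by Lemma 5(a). It therefore suffices to count wrong pairs with faithful $J$. For such a pair, let $J^*$ be the twin of $J$. Then $(B,J^*)$ is a collision. The intervals $J^*$ are disjoint and occur in the same order as their blocks $B$.

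*Step 2: most segments are matched with their own twins.* If $S$ has a segment match with a true segment $S'$, let $f(S)$ be the twin of $S'$. The partial map $f$ on the segments of $x$ is strictly increasing and preserves labels. It is undefined on at most $2K$ segments.

Call $S$ *fixed* if $f(S)=S$. If $S$ is not fixed, the sequence $S,f(S),f^2(S),\dots$ is strictly monotone. It therefore ends at a segment where $f$ is undefined, and that segment has the same label as $S$.

Each label occurs at most $c$ times. Hence **at most $2Kc$ segments are not fixed**.

*Step 3: counting collisions.* A *zone* is a maximal stretch of consecutive segments that are not fixed. Write $|Z|$ for the number of segments in a zone $Z$.

The block $B$ of a wrong pair lies in some zone $Z$. The fixed segments bordering $Z$ are matched with their own twins. Both the alignment and the twin correspondence preserve order, so $J^*$ also lies in $Z$.

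If $|Z|\le\Delta$, this contradicts (H1).

If $|Z|>\Delta$, the zone meets $w\le|Z|/\Delta+2\le3|Z|/\Delta$ windows. At most $w$ of the disjoint intervals $J^*$ cross a window boundary. Every other collision determines a pair of windows, one containing $B$ and one containing $J^*$. These pairs are nondecreasing in both coordinates, so at most $2w$ distinct pairs occur. By (H2), each accounts for at most $L$ collisions.

The zone therefore contributes at most $w+2wL\le9L|Z|/\Delta$ collisions. Summing over the zones gives at most
$$\frac{9L}{\Delta}\cdot2Kc=18K.\qquad∎$$

### 7.4 Proof of Theorem 1

After $h=O(1)$ such steps, Bob has a good table of phrases. Alice syncs the vector that gives, at each phrase address, the two indices of light words describing that phrase. Bob predicts all but $O(k)$ entries, so this costs $O(kL)$ bits. He then knows every phrase, and hence $x$.

The two name primes, the dictionary, the labels, the local primes, the $h$ refinement steps and the final vector each cost $O(kL)$ bits. Alice computes all of them from $x$ alone.

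Every vector, list and search space has size $n^{O(1)}$, with an exponent independent of $k$. Every step is deterministic. ∎

## 8. Block moves: proof of Theorem 2

Sections 3–5 do not depend on the order of the common pieces. We replace the two remaining stages.

### The labels

We repeatedly halve the largest multiplicity of a symbol. Suppose $X$ and $Y$ are $(P,E)$-close, and each symbol occurs at most $\mu\ge2$ times in $X$.

Alice syncs the occurrence counts of adjacent pairs in $X$. These differ from Bob's in $O(P+E)$ entries. Call a pair *strong* if it occurs more than $\mu/2$ times in $X$. Each symbol begins at most one strong pair.

Both parties cut their strings inside every adjacent pair that is not strong. They replace each resulting part by the triple
$$(\text{first symbol},\ \text{length},\ \text{following symbol or end of string}).$$
The triple determines the part, by following strong pairs. Unless the part is the last one, the triple also determines the pair at its right boundary, which is not strong. So each triple occurs at most $\lfloor\mu/2\rfloor$ times in Alice's new string.

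A part containing no exposed position has a twin part with the same triple. Within each piece, these parts are consecutive. So the new strings are $(P,E+2P)$-close.

To keep the alphabet small, Alice syncs the set of her triples. Both parties rename triples by their rank in this set, and Bob writes $0$ for any other triple.

After $O(\log c)$ steps, Alice's string has distinct symbols. She sends its first symbol and syncs its set of adjacent pairs. Bob recovers this string and undoes the steps.

Throughout, $P=O(k)$ and $E=O(k\log c)$. The total cost is $O(kL\log^2c)$.

### The segments

Use the blocks of Section 7.1 with $F=2$ and $h=O(\log L)$. At depth $0$, use any matching of equal labels that leaves at most $K$ segments of $x$ unmatched. As before, this gives at most $2K$ errors.

The tag of a block is now its full name, together with a bit saying whether it is heavy. Given a good table of depth $d-1$, Bob learns all tags of depth $d$ from $O(kL)$ bits.

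He takes the light blocks from his depth-$0$ table. There is at most one in each segment, so this causes at most $2K$ errors.

For the heavy blocks, he solves a linear program. It has a weight $z(B,J)\ge0$ for each heavy block $B$ and each heavy framed interval $J$ of $y$ with the same name. He maximizes the total weight subject to
$$\sum_Jz(B,J)\le1\ \text{ for each }B,\qquad \sum_B\sum_{J\ni p}z(B,J)\le1\ \text{ for each position }p.$$
Matching faithful blocks with their twins is feasible. By Lemma 5(a), an optimal solution therefore has total deficit
$$\sum_B\Bigl(1-\sum_Jz(B,J)\Bigr)=O(k).$$

Again by Lemma 5(a), at most $O(k)$ unfaithful heavy framed intervals of $y$ can be pairwise disjoint. The greedy algorithm for intervals then gives $O(k)$ positions that meet all of them. So they carry total weight $O(k)$.

Every faithful $J$ with the same name as $B$ has the correct marked word. For each $B$, Bob chooses the marked word carrying weight more than $1/2$, if there is one. He can fail only if the deficit of $B$ and its weight on unfaithful intervals add up to at least $1/2$. This happens for $O(k)$ blocks.

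So Bob has a good table at every depth, with a constant independent of the depth. He finishes as in Section 7.4. The total length is
$$O(kL\log^2c+kLh)=O(k\log n\,(\log\log n)^2).\qquad∎$$

## 9. Consequences

Parts (i) and (ii) below are zero-error, polynomial-time counterparts, for edit distance, of the incremental scheme and the rate region in [1].

**Corollary 3.** For binary strings, the following are achievable in deterministic polynomial time.

(i) *Incremental coding.* Without knowing $k$, Alice emits one stream depending only on $x$. Any receiver who knows that his string is within edit distance $k$ of $x$ recovers $x$ from the first $O(k\log n)$ bits.

(ii) *Two separate encoders.* Let $x,y\in\{0,1\}^n$ be within edit distance $k$. For every $0\le m\le n$, a decoder without side information recovers both strings from separately computed messages of lengths
$$R_x=m+O(k\log n),\qquad R_y=n-m+O(k\log n).$$
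Conversely, any fixed-length scheme that works for all such pairs has
$$R_x,R_y\ge\log_2\binom nk,\qquad R_x+R_y\ge n+\log_2\binom nk.$$

(iii) *Systematic codes.* For every $k\le n/2$, there is a systematic code for $n$-bit messages that corrects $k$ edits with $O(k\log n)$ redundant bits.

*Proof.* (i) Concatenate the messages of Theorem 1 for the distances $1,2,4,\dots$, capped at $n$.

(ii) The first encoder sends $x_1\cdots x_m$, and the second sends $y_{m+1}\cdots y_n$. Each also sends its message from Theorem 1 for distance $\min(3k,n)$.

The length-$m$ prefixes of $x$ and $y$ are within distance $2k$. So the concatenation of the two transmitted parts is within distance $2k$ of $y$ and $3k$ of $x$. It serves as side information for both. The converse follows by counting pairs at Hamming distance $k$.

(iii) Append to $x$ its message for distance $2k$, protected against $2k$ edits by the code of [19]. That code has constant rate and corrects a constant fraction of edits in polynomial time, so the appended part has $O(k\log n)$ bits.

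Split the received word after $n$ symbols. Each part is within $2k$ edits of the corresponding original. Decode the second part, and then the first. ∎

In (ii), the two parts sent in the clear can be compressed by any lossless method. Taking $m=n$ and using the Lempel–Ziv algorithm gives the corner point $\bigl(LZ(x)+O(k\log n),\ O(k\log n)\bigr)$, where $LZ(x)$ is the Lempel–Ziv code length of $x$.

## References

1. N. Merhav, Universal Slepian–Wolf coding for individual sequences, arXiv:2403.07409, 2024.
2. J. Ziv and A. Lempel, Compression of individual sequences via variable-rate coding, *IEEE Trans. Inform. Theory* 24, 1978.
3. A. Orlitsky, Interactive communication: balanced distributions, correlated files, and average-case complexity, FOCS 1991.
4. D. Chumbalov and A. Romashchenko, On the combinatorial version of the Slepian–Wolf problem, *IEEE Trans. Inform. Theory* 64, 2018.
5. D. Belazzougui, Efficient deterministic single round document exchange for edit distance, arXiv:1511.09229, 2015.
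6. K. Cheng, Z. Jin, X. Li and K. Wu, Deterministic document exchange protocols, and almost optimal binary codes for edit errors, FOCS 2018 and *J. ACM*, 2022. arXiv:1804.05776.
7. B. Haeupler, Optimal document exchange and new codes for insertions and deletions, FOCS 2019. arXiv:1804.03604.
8. U. Irmak, S. Mihaylov and T. Suel, Improved single-round protocols for remote file synchronization, INFOCOM 2005.
9. K. Cheng, Z. Jin, X. Li and K. Wu, Block edit errors with transpositions: deterministic document exchange protocols and almost optimal binary codes, arXiv:1809.00725, 2018.
10. J. Sima, R. Gabrys and J. Bruck, Optimal systematic $t$-deletion correcting codes, ISIT 2020.
11. H. Narayanan, V. Ramkumar, R. Bitar and A. Wachter-Zeh, Coding schemes for document exchange under multiple substring edits, arXiv:2601.18441, 2026.
12. R. Gabrys, S. Singhvi and E. Yaakobi, Making every edit count: efficient binary edit correction at the Gilbert–Varshamov bound, arXiv:2611.04023, 2026.
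13. H. Xie and Z. Chen, Explicit edit codes via multicoloring, arXiv:2611.16835, 2026.
14. R. Cole and U. Vishkin, Deterministic coin tossing with applications to optimal parallel list ranking, *Information and Control* 70, 1986.
15. K. Mehlhorn, R. Sundar and C. Uhrig, Maintaining dynamic sequences under equality tests in polylogarithmic time, *Algorithmica* 17, 1997.
16. G. Cormode and S. Muthukrishnan, The string edit distance matching problem with moves, *ACM Trans. Algorithms* 3, 2007.
17. J. Naor and M. Naor, Small-bias probability spaces: efficient constructions and applications, *SIAM J. Comput.* 22, 1993.
18. R. Karp and M. Rabin, Efficient randomized pattern-matching algorithms, *IBM J. Res. Dev.* 31, 1987.
19. L. Schulman and D. Zuckerman, Asymptotically good codes correcting insertions, deletions, and transpositions, *IEEE Trans. Inform. Theory* 45, 1999.
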